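# Hereditarily just infinite groups of intermediate growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finitely generated, residually finite, hereditarily just infinite groups of intermediate growth, answering a question of Grigorchuk. More generally, every finitely generated residually finite group embeds in a finitely generated hereditarily just infinite group, by an embedding that preserves torsion, amenability and subexponential growth. The profinite completion of the larger group is an iterated wreath product of alternating groups in product action. We also obtain hereditarily just infinite groups of non-uniform exponential growth, answering a question of Sauer and Schesler.

## 1. Introduction

An infinite group is *just infinite* if all its proper quotients are finite. It is *hereditarily just infinite* (h.j.i.) if it is **residually finite** and all its subgroups of finite index are just infinite. By work of Wilson [21] and Grigorchuk [11], the study of finitely generated just infinite groups reduces to three classes: branch groups, simple groups and h.j.i. groups.

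**Previous results.** In the profinite category, Wilson [23] constructed h.j.i. groups that contain every countably based profinite group. Klopsch and Vannacci [17] refined this embedding theorem using iterated wreath products in product action.

Finitely generated discrete h.j.i. groups are much scarcer. The known families are (see [16]):

- $\mathbb Z$ and $D_\infty$;
- the higher rank lattices covered by Margulis' normal subgroup theorem;
- the torsion groups of Ershov and Jaikin-Zapirain [8];
- the torsion groups with positive first $\ell^2$-Betti number of Kionke and Schesler [16].

There are also locally finite h.j.i. groups [7]. To my knowledge, no finitely generated amenable example other than $\mathbb Z$ and $D_\infty$ was known.

Groups of intermediate growth were found among branch groups by Grigorchuk [10] and among simple groups by Nekrashevych [18]. Grigorchuk asked whether every finitely generated h.j.i. group has polynomial or exponential growth [6, Problem (G5)]. The question is relevant to the reductions of his Gap Conjecture [12].

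The h.j.i. case has also been missing elsewhere. Kionke and Schesler embedded finitely generated residually finite groups into branch groups and into simple groups while preserving amenability [14, 15]. Non-uniform exponential growth occurs among branch groups and simple groups, and Sauer and Schesler [20] ask whether it occurs among h.j.i. groups.

**New results.** Write $\operatorname{vol}_G(r)$ for the size of the ball of radius $r$ in a finitely generated group $G$. Let $\eta\approx0.8105$ be the real root of $x^3+x^2+x-2$, and put
$$\alpha=\log 2/\log(2/\eta)\approx 0.7674 .$$
This is the growth exponent of the first Grigorchuk group $\mathcal G$ [1, 9].

**Theorem A.** *There is a finitely generated h.j.i. torsion group $G$ of intermediate growth. It satisfies*
$$\lim_{r\to\infty}\frac{\log\log\operatorname{vol}_G(r)}{\log r}=\alpha .$$

**Theorem B.** *Let $H$ be a finitely generated residually finite group. There is a finitely generated h.j.i. group $G$ that contains $H$ and $\mathcal G$ and has the following properties.*

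1. *If $H$ is torsion, amenable, or of subexponential growth, then so is $G$.*
2. *Suppose $\log\operatorname{vol}_H(r)=O(r^\beta)$ for a given $\beta\in[0,1)$, and put $\theta=\alpha+\beta-\alpha\beta$. Then, for a suitable generating set, $\log\operatorname{vol}_G(r)\le r^{\theta}(\log r)^2$ for all large $r$.*
3. *$G$ does not have uniform exponential growth.*
4. *The profinite completion $\widehat G$ is an infinitely iterated wreath product of alternating groups with respect to product actions.*

By (4), $\widehat G$ is one of the h.j.i. profinite groups $W^{\rm pa}(\mathcal S)$ studied in [17].

**Corollary C.**

1. *There are continuum many finitely generated h.j.i. groups of intermediate growth.*
2. *There are finitely generated h.j.i. groups of non-uniform exponential growth, both amenable and non-amenable.*
3. *A countable group embeds in a finitely generated h.j.i. group if and only if it is residually finite.*

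**Method.** The group $G$ is a limit of marked groups $\Delta_k$. Each $\Delta_k$ is an extension of a group of finitary permutations, decorated with elements of $H$, by a group commensurable with a power of $\mathcal G$.

To obtain $\Delta_{k+1}$, we multiply the underlying set by a finite quotient $Q_k$ of $\Delta_k$. We then repeat the finitary parts of the generators periodically, with a very long period. Short relations survive and $Q_k$ remains a quotient, while short non-trivial elements now have normal closure of finite index. We also insert a new finitary part, which mixes the points of $Q_k$ and allows the step to be repeated.

Sparse perturbations of $\mathcal G$ were used in [3, 19]. Our growth estimates use Bartholdi's weights [1], the inverted orbits of Bartholdi and Erschler [2], and the traverses of Bartholdi, Nekrashevych and Zheng [5]. The idea of moving generators far apart to lower the growth rate comes from [4].

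## 2. Preliminaries

Groups act on the right, $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. We write $\langle x^M\rangle$ for the group generated by the $M$-conjugates of $x$. The group $\operatorname{Alt}(U)$ consists of the even permutations of $U$ with finite support. A cover of a set is *connected* if its intersection graph is connected.

### 2.1. The Grigorchuk group

The group $\mathcal G=\langle a,b,c,d\rangle$ acts on finite and infinite binary words. Sections are defined by $(vx)g=(vg)(x\,g|_v)$. The generator $a$ changes the first letter. The other generators fix the first letter, and their sections at $0$ and $1$ are
$$b=(a,c),\qquad c=(a,d),\qquad d=(1,b).$$
The generators are involutions, and $V=\{1,b,c,d\}$ is a Klein four-group. Put $A=V\cup\{a\}$, and let $\operatorname{St}(m)$ be the subgroup fixing all words of length $m$. We use the following known facts.

**(G1)** $\mathcal G$ is an infinite torsion group, transitive on the words of each length [13, Ch. VIII]. It satisfies $\log\operatorname{vol}_{\mathcal G}(r)=O(r^\alpha)$ [1] and $\log\operatorname{vol}_{\mathcal G}(r)\ge r^{\alpha-o(1)}$ [9].

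**(G2)** The normal closure $K$ of $(ab)^2$ has finite index. For every family $(k_v)_{v\in\{0,1\}^n}$ in $K$, some element of $K\cap\operatorname{St}(n)$ has the sections $k_v$ [13, Ch. VIII].

The element $(ab)^2=(ca,ac)$ maps $00$ to $01$. We need two more elementary facts.

**(G3)** Every $g\in\mathcal G$ is the section at $000$ of an element of $K$ that fixes $000$.

To see this, let $K_j$ be the group of sections at $0^j$ of elements of $K$ fixing $0^j$. By (G2), $K\le K_1$, and hence $K_j\le K_{j+1}$ for all $j$. We have $ca\in K_1$ and $ad=(ca)^2|_0\in K_2$. Thus $b=ca\cdot ad\in K_2$ and $a=b|_0\in K_3$. So $K_3=\mathcal G$.

**(G4)** An element of $V$ changes at most the letter after the first $0$. For $j\ge1$, the sections of generators lie in $V$ at $1^j$, lie in $\{1,a\}$ at $1^{j-1}0$, and are trivial at all other words of length $j$. A generator that moves a word has trivial section there.

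This is immediate from the definition.

Let $X$ be the set of infinite words that are eventually $0$, and put $o=0^\infty$. By (G1) and (G4), $X$ is a $\mathcal G$-orbit. Balls of radius $r$ in its Schreier graph have at most $2r+1$ points.

For a non-empty finite set $F$, put
$$\Omega=F\times X,\qquad W_n=F\times\{0,1\}^n,\qquad \Omega_n=\{wo:w\in W_n\}.$$
The finite sets $\Omega_n$ increase to $\Omega$. For $\omega=wo$ with $w\in W_n$, and $x\in X$, write $\langle\omega,x\rangle_n=wx$. This identifies $\Omega$ with $\Omega_n\times X$.

The group $T_m=\mathcal G\wr\operatorname{Sym}(W_m)$ acts faithfully on $\Omega=W_m\times X$, and $T_m\le T_{m+1}$. Let $\gamma\in T_m$.

**(T1)** If $\gamma\neq1$, then $\gamma$ moves infinitely many points of $\Omega$.

**(T2)** For each $\omega\in\Omega$ and all large $n$, we have $\langle\omega,x\rangle_n\gamma=\langle\omega\gamma,x\rangle_n$ for all $x\in X$. If $\gamma\in\operatorname{Sym}(W_m)$, this holds whenever $n\ge m$ and $\omega\in\Omega_n$.

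(T1) holds because $\gamma$ is continuous in the product topology, in which $\Omega$ has no isolated points. For (T2), note that the sections of a fixed $g\in\mathcal G$ at long prefixes of a fixed point of $X$ are trivial. This is true for generators by (G4), and hence for their products.

### 2.2. Decorated alternating groups

Let $J$ be a group and $\Omega$ any set. The group $J^\Omega\rtimes\operatorname{Sym}(\Omega)$ acts on $\Omega$, and it acts on $\Omega\times J$ by $(\omega,h)f\pi=(\omega\pi,hf(\omega))$.

For $U\subseteq\Omega$, let $E(J,U)$ be the group of all $f\pi$ such that $\pi\in\operatorname{Alt}(U)$, the support of $f$ is a finite subset of $U$, and the product of the values of $f$ lies in $[J,J]$. Then $E(J,U)^y=E(J,Uy)$ for every $y\in J^\Omega\rtimes\operatorname{Sym}(\Omega)$.

For $\xi\ne\zeta$, let $e_{\xi,\zeta}(h)$ be the function with value $h$ at $\xi$, value $h^{-1}$ at $\zeta$, and value $1$ elsewhere. Suppose that $y$ fixes the three points of a 3-cycle $\pi$, with coordinate $h$ at one of them, $\xi$, and coordinate $1$ at the other two. Then
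$$[\pi,y]=e_{\xi,\xi\pi}(h).\tag{1}$$

**Lemma 1.** *Let $J=\langle h_1,\dots,h_k\rangle$ and $|U|\ge5$.*

*(a) For any choice of points $\xi_i\ne\zeta_i$ in $U$, the group $E(J,U)$ is generated by $\operatorname{Alt}(U)$ and the elements $e_{\xi_i,\zeta_i}(h_i)$. It is the normal closure of $\operatorname{Alt}(U)$, and so is perfect.*

*(b) If $(U_\lambda)$ is a connected cover of $U$ by sets of size at least $5$, then the groups $E(J,U_\lambda)$ generate $E(J,U)$.*

*(c) Suppose $|U|\ge10$. Let $y\in J^\Omega\rtimes\operatorname{Sym}(\Omega)$ move a point of $U$, with $Uy=U$ or $Uy\cap U=\varnothing$. Then $E(J,U)\le\langle y^{E(J,U)}\rangle$.*

*(d) $J$ embeds in $E(J,U)$ for every sufficiently large finite $U$.*

*Proof.* (a) Let $M$ be the subgroup generated. Let $J_0$ be the set of $h$ such that $e_{\xi,\zeta}(h)\in M$ for all $\xi\neq\zeta$ in $U$. It contains the $h_i$ and is closed under inversion.

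For distinct $\xi,\xi',\zeta$, the commutator $[e_{\zeta,\xi}(h),e_{\zeta,\xi'}(h')]$ is supported at $\zeta$, with value $[h,h']$. The functions $e_{\xi,\zeta}(hh')$ and $e_{\xi,\zeta}(h)e_{\xi,\zeta}(h')$ differ only by the factor $[h'^{-1},h^{-1}]$ at $\zeta$. So $J_0$ is closed under products, and $J_0=J$.

Thus $M$ contains all $e_{\xi,\zeta}(h)$, and all functions supported at one point with value in $[J,J]$. These generate the base group of $E(J,U)$. The claim about the normal closure follows from (1), applied to $y=e_{\xi,\zeta}(h)$.

(b) Alternating groups on two intersecting sets of size at least $3$ generate the alternating group on their union. Now use (a).

(c) Put $E=E(J,U)$ and $M=\langle y^E\rangle$. We claim that some $y_1\in M$ moves a 5-element set $U_1\subseteq U$ off itself. If $Uy\cap U=\varnothing$, take $y_1=y$. Otherwise $M\cap E$ is normal in $E$ and contains $[y,E]$. Its image in $\operatorname{Alt}(U)$ is a non-trivial normal subgroup, hence all of $\operatorname{Alt}(U)$, and the claim follows.

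For $\sigma,\tau\in\operatorname{Alt}(U_1)$ we get $[\sigma,\tau]=[[y_1,\sigma],\tau]\in M$. So $M$ contains $\operatorname{Alt}(U)$ by simplicity, and it contains $E$ by (a).

(d) Let $(\lambda_1,\dots,\lambda_t)\colon J\to\mathbb Z^t$ be the torsion-free abelianization, and let $g_1,\dots,g_t$ lift the standard basis. The map
$$h\mapsto(h,g_1^{-\lambda_1(h)},\dots,g_t^{-\lambda_t(h)})$$
is an injective homomorphism. The product of its coordinates is a torsion element of $J/[J,J]$. Repeat the tuple $p$ times, where $p$ is the order of the torsion subgroup of $J/[J,J]$. The product of all coordinates then lies in $[J,J]$. ∎

### 2.3. Stages

Fix $H$ as in Theorem B. Choose a finite set $X_0\subset X$ with $oA\subseteq X_0$ and $|X_0|\ge5$, so large that $H$ embeds in the finitely generated group
$$B=E(H,\{1,2\}\times X_0).$$
Since $X_0s$ meets $X_0$ for each $s\in A$, the sets $X_0g$ with $g\in\mathcal G$ form a connected cover of $X$.

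Put $\Lambda=\mathcal G*B$. Let $S$ consist of $a,b,c,d$ and a finite symmetric generating set of $B$. Quotients of $\Lambda$ carry the generating set $S$ unless stated otherwise.

A *tame action of level $m$* on $\Omega=F\times X$ is a homomorphism $\rho\colon\Lambda\to T_m$ such that:

- $\rho(B)\le\operatorname{Sym}(W_m)$;
- $\mathcal G$ acts diagonally on $F\times X$, for some action on $F$ in which $\operatorname{St}(m)$ acts trivially.

By (T1), the groups $E(H,\Omega)$ and $T_m$ generate their semidirect product inside $H^\Omega\rtimes\operatorname{Sym}(\Omega)$.

**Definition.** A *stage* consists of a finite set $F$ with $|F|\ge2$, an integer $m\ge0$, and a homomorphism $\delta\colon\Lambda\to E(H,\Omega)\rtimes T_m$ such that:

- the projection $\rho\colon\Lambda\to T_m$ of $\delta$ is tame of level $m$, and $\delta=\rho$ on $\mathcal G$;
- $\delta$ is injective on $B$;
- $\delta(\Lambda)$ contains $E(H,\Omega)$.

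For a stage, put
$$\Gamma=\rho(\Lambda),\qquad \Delta=\delta(\Lambda)=E(H,\Omega)\rtimes\Gamma .$$
Let $Q$ be the finite group that $\Gamma$ induces on $W_m$, and put $L=\ker(\Lambda\to Q)$.

The *initial stage* has $F=\{1,2\}$ and $m=0$, and $\delta|_B$ is the inclusion. It is a stage by Lemma 1(b), and it has $Q=1$.

## 3. The inductive step

Fix a stage, a finite quotient $\bar H$ of $H$, and a faithful transitive $Q$-set $Z=R\backslash Q$, where $R\le Q$. Since $B$ is finitely generated, there is $m_1>m$ with
$$\delta(B)\le E(H,\Omega_{m_1})\rtimes\operatorname{Sym}(W_m).$$
Put
$$I=\bar H\times\{1,2\},\qquad F'=F\times Q\times I,\qquad \Omega'=F'\times X=\Omega\times Q\times I .$$
The symbols $W'_n,\Omega'_n,T'_n$ refer to $F'$. A point with $Q$-coordinate $q$ has *colour* $Rq\in Z$. A subscript $z\in Z$ selects the points of colour $z$.

For $\gamma\in\Gamma$ with image $\bar\gamma\in Q$, define
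$$(\omega,q,i)\tilde\gamma=(\omega\gamma,q\bar\gamma,i).$$
This gives a tame action $\tilde\rho$ of level $m$ on $\Omega'$.

Call a homomorphism $\varphi\colon E(H,\Omega)\to E(H,\Omega')$ *admissible* if
$$\varphi(\sigma^\gamma)=\varphi(\sigma)^{\tilde\gamma}\quad\text{and}\quad \varphi(E(H,U))\le E(H,U\times Q\times I)$$
for all $\sigma\in E(H,\Omega)$, $\gamma\in\Gamma$ and $U\subseteq\Omega$.

**Lemma 2.** *There are admissible homomorphisms $\varphi_1,\dots,\varphi_\nu$ and an index $\mu<\nu$ with the following properties.*

*(a) The images of $\varphi_1,\dots,\varphi_\mu$ generate $P=\prod_{z\in Z}\operatorname{Alt}(\Omega'_z)$. The map $\varphi_1$ is the natural action on the first factor of $\Omega'=(\Omega\times\bar H)\times Q\times\{1,2\}$.*

*(b) The images of $\varphi_{\mu+1},\dots,\varphi_\nu$ generate $E(H,\Omega')$, and $\varphi_\nu$ is injective.*

*Proof.* Let $j\colon\Omega\times Q\to\Omega'$ be a $\Gamma$-equivariant injection that preserves the $\Omega$-coordinate. It defines an admissible homomorphism: $\sigma$ acts by $j(\omega,q)\mapsto j(\omega\sigma,q)$, and trivially off the image of $j$.

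Let $\operatorname{pr}\colon\Omega\to W_m$ be the prefix map. The function
$$\chi(\omega,q)=\operatorname{pr}(\omega)q^{-1}\in W_m$$
is $\Gamma$-invariant, and it is surjective for each fixed $q$. So for each function $f\colon W_m\to I$, the injection
$$j_f(\omega,q)=(\omega,q,f(\chi(\omega,q)))$$
defines an admissible homomorphism $\psi_f$. The images of all the $\psi_f$ generate a subgroup $M$ of $\prod_{q\in Q}P_q$, where $P_q=\operatorname{Alt}(\Omega\times\{q\}\times I)$. We show that $M$ is the whole product.

Since $|W_m|\ge2$, given two functions $W_m\to I$ there is a third that agrees with each of them somewhere. So the sets $j_f(\Omega\times\{q\})$ form a connected cover of $\Omega\times\{q\}\times I$. Hence $M$ projects onto each $P_q$.

Let $q\ne q'$. As $Q$ acts faithfully on $W_m$, there is $\omega$ with $\chi(\omega,q)\ne\chi(\omega,q')$. Choose $f,f'$ that agree at $\chi(\omega,q)$ and differ at $\chi(\omega,q')$. Choose 3-cycles $\sigma,\tau$ whose supports meet exactly in $\omega$. Then $[\psi_f(\sigma),\psi_{f'}(\tau)]$ is non-trivial in $P_q$ and trivial in $P_{q'}$.

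Since $P_q$ is simple, $\ker(M\to P_{q'})$ projects onto $P_q$. Since $P_q$ is perfect, the iterated commutator of these kernels over all $q'\ne q$ equals $P_q$. Thus $M=\prod_qP_q$.

Now fix $w_0\in W_m$ and distinct $i_1,i_2\in I$. For each $\kappa\in R$, add the homomorphism defined by the injection
$$(\omega,q)\mapsto\begin{cases}(\omega,\kappa q,i_1)&\text{if }\chi(\omega,q)=w_0,\\(\omega,q,i_2)&\text{otherwise.}\end{cases}$$
Its image lies in $P$. For each $q$, this image contains a finitary permutation that moves a point with $Q$-coordinate $q$ to one with $Q$-coordinate $\kappa q$. Conjugating $P_q$ by it gives the alternating group of a set that meets both $\Omega\times\{q\}\times I$ and $\Omega\times\{\kappa q\}\times I$.

By Lemma 1(b), all these images together generate $P$. The stated map $\varphi_1$ is admissible and has image in $P$, so we may add it. This proves (a).

For (b), run the same argument with $\kappa$ ranging over all of $Q$. This generates $\operatorname{Alt}(\Omega')$. Add the injective map $\varphi_\nu$ that places a copy of $\sigma$, with its $H$-coordinates, on each set $\Omega\times\{q\}\times\{i\}$. Formula (1) with $y=\varphi_\nu(e_{\xi,\zeta}(h))$, together with Lemma 1(a), shows that we now generate $E(H,\Omega')$. ∎

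The orbit $oK$ is infinite. Choose distinct points $x_1,\dots,x_\nu$ in it. Choose $\ell\ge3$ so that $x_i=v_io$ for words $v_i$ of length $\ell-2$. Define pairwise disjoint subsets of $X$ by
$$C_i=v_i00X\quad(i\le\mu),\qquad C_i=\{x_i\}\quad(i>\mu).$$

**All these data are now fixed. Only the parameter $n\ge m_1$ will vary.** Put $m'=n+\ell$ and $W'=W'_{m'}$.

For $\tau\in E(H,\Omega'_n)$ and $C\subseteq X$, let $\tau[C]$ be the element that is a copy of $\tau$ on $\langle\Omega'_n,x\rangle_n$ for each $x\in C$, and is trivial elsewhere. For $\sigma\in E(H,\Omega_n)$ and $\gamma\in\Gamma$, define
$$\Phi_n(\sigma\gamma)=\varphi_1(\sigma)[C_1]\cdots\varphi_\nu(\sigma)[C_\nu]\;\tilde\gamma .$$

The first $\nu$ factors have disjoint supports. Those with $i\le\mu$ lie in $\prod_z\operatorname{Alt}(W'_z)\le T'_{m'}$. Those with $i>\mu$ lie in $E(H,\Omega')$. So $\Phi_n$ takes values in $E(H,\Omega')\rtimes T'_{m'}$. It is injective on its domain, because $\varphi_\nu$ and $\gamma\mapsto\tilde\gamma$ are injective.

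By admissibility and (T2), for fixed $\sigma$ and $\gamma$ we have $\Phi_n(\sigma^\gamma)=\Phi_n(\sigma)^{\tilde\gamma}$ for all large $n$. Hence, for fixed $y,y'\in\Delta$,
$$\Phi_n(yy')=\Phi_n(y)\Phi_n(y')\quad\text{for all large }n.$$
If $y,y'\in\delta(B)$, this holds for all $n\ge m_1$, by the second part of (T2). It also holds for all $n\geq m_1$ on $\delta(\mathcal G)$.

So there is a homomorphism $\delta'\colon\Lambda\to E(H,\Omega')\rtimes T'_{m'}$, depending on $n$, that equals $\Phi_n\circ\delta$ on $\mathcal G$ and on $B$. For every fixed $u\in\Lambda$,
$$\delta'(u)=\Phi_n(\delta(u))\quad\text{for all large }n.\tag{2}$$
Define $\rho',\Gamma',\Delta',Q',L'$ from $\delta'$ as for a stage.

**Proposition 3.** *For all large $n$, the triple $(F',m',\delta')$ is a stage, and there is a finite set $Y$ with $|Y|\ge10$ such that*
$$\Gamma'=E(\mathcal G,Y)\wr_ZQ,\qquad Q'=\operatorname{Alt}(Y)\wr_ZQ .$$
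*The composite $\Lambda\to Q'\to Q$ is the original map. Moreover, for each fixed $u\in\Lambda$, the following hold for all large $n$.*

*(a) $\delta'(u)=1$ if and only if $\delta(u)=1$.*

*(b) If $\delta(u)$ acts non-trivially on $\Omega\times\bar H$, then $u\notin L'$ and $\delta'(L)\le\delta'(\langle u^L\rangle)$.*

*Proof.* By construction, $\rho'$ is tame of level $m'$, it agrees with $\delta'$ on $\mathcal G$, and $\delta'$ is injective on $B$. Part (a) follows from (2) and the injectivity of $\Phi_n$.

*Step 1: separating the factors of $\Phi_n$.* For $k\in K$, (G2) gives an element of $\operatorname{St}(n)$ whose sections at level $n$ all equal $k$. It acts trivially on $F'$. So its image $k^*\in\Delta'$ acts by $\langle\omega,x\rangle_n\mapsto\langle\omega,xk\rangle_n$, and $\tau[C]^{k^*}=\tau[Ck]$.

Fix $j$. Let $k\in K\cap\operatorname{St}(\ell-2)$ have section $(ab)^2$ at $v_j$ and trivial sections at the other words of that length. It fixes $C_i$ for $i\ne j$. It moves $C_j$ into $v_j01X$, which is disjoint from every $C_i$. Therefore
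$$[\Phi_n(\sigma),\Phi_n(\tau)^{k^*}]=\prod_{i\ne j}\varphi_i([\sigma,\tau])[C_i].$$

Fix $\sigma,\tau\in E(H,\Omega)\le\Delta$. By (2), $\Phi_n(\sigma)$ and $\Phi_n(\tau)$ lie in $\Delta'$ for large $n$. Comparing the last display with $\Phi_n([\sigma,\tau])$ gives $\varphi_j([\sigma,\tau])[C_j]\in\Delta'$. Since $E(H,\Omega)$ is perfect, each fixed $\sigma$ satisfies $\varphi_j(\sigma)[C_j]\in\Delta'$ for large $n$.

An element of $K$ that maps $x_j$ to $o$ maps $C_j$ to $0^\ell X$ if $j\le\mu$, and to $\{o\}$ otherwise. By Lemma 2, for any fixed $\pi\in P$ and $\tau\in E(H,\Omega')$,
$$\pi[0^\ell X]\in\Delta'\quad\text{and}\quad\tau\in\Delta'\qquad\text{for all large }n.\tag{3}$$

*Step 2: the finitary part.* The group $E(H,F'\times X_0)$ is finitely generated, so by (3) it lies in $\Delta'$ for large $n$. Its $\mathcal G$-conjugates are the groups $E(H,F'\times X_0g)$. By Lemma 1(b), they generate $E(H,\Omega')$. So we have a stage, and $\Gamma'=\Delta'\cap T'_{m'}$.

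*Step 3: the group $\Gamma'$.* Take $n$ so large that $X_0\subseteq\{0,1\}^no$. Let $U_0$ be the set of prefixes of length $m'$ of the points of $X_0$. These prefixes all end in $000$. By (3), for large $n$ we have $\operatorname{Alt}(F'_z\times U_0)\le\Gamma'$ for every colour $z$.

Let $v\in U_0$ and $g\in\mathcal G$. By (G2) and (G3), some element of $\operatorname{St}(m'-3)$ fixes every word of $U_0$, has section $g$ at $v$, and has trivial sections at the other words of $U_0$. It acts trivially on $F'$. Apply (1) to this element and a 3-cycle of $F'_z\times U_0$ with exactly one point over $v$. Lemma 1(a) then gives $E(\mathcal G,F'_z\times U_0)\le\Gamma'$ for every $z$.

The group $\mathcal G$ permutes the colours. Conjugating by it gives $E(\mathcal G,F'_z\times U_0g)\le\Gamma'$ for all $z$ and $g$. By Lemma 1(b),
$$\prod_{z\in Z}E(\mathcal G,W'_z)\le\Gamma'.$$

Use coset representatives of $R$ to identify each $W'_z$ with $Y=W_{m'}\times R\times I$. An element $\tilde\gamma$ permutes the colours as $\bar\gamma$ does, and it ignores the factor $\{1,2\}$ of $I$. So each of its components in $\mathcal G\wr\operatorname{Sym}(Y)$ consists of two identical copies. Since $\mathcal G/[\mathcal G,\mathcal G]$ has exponent $2$, these components lie in $E(\mathcal G,Y)$.

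The other factors of the generators $\rho'(s)$ lie in $\operatorname{Alt}(Y)^Z$. This proves the assertions about $\Gamma'$ and $Q'$. It also gives
$$\delta'(L)=E(H,\Omega')\rtimes\prod_zE(\mathcal G,W'_z).\tag{4}$$

*Step 4: proof of (b).* Suppose $\delta(u)$ maps $(\omega,h)\in\Omega\times\bar H$ to $(\omega_1,h_1)\ne(\omega,h)$. Let $\bar u$ be the image of $u$ in $Q$. By (2), (T2) and the definition of $\varphi_1$, for large $n$ and all $q\in Q$,
$$\langle(\omega,q,h,1),x_1\rangle_n\,\rho'(u)=\langle(\omega_1,q\bar u,h_1,1),x_1\rangle_n .$$
So $\rho'(u)$ moves a point of $W'$ of every colour. In particular $u\notin L'$.

Put $M=\delta'(\langle u^L\rangle)$. It is normalized by the group (4). By (T1), $\delta'(u)$ moves a point of $\Omega'$, so Lemma 1(c) gives $E(H,\Omega')\le M$. Hence $\rho'(u)\in M$. A second application of Lemma 1(c) gives $E(\mathcal G,W'_z)\le M$ for every $z$. Thus $M$ contains (4). ∎

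## 4. Growth estimates

In this section, $C$ denotes constants that may change from line to line. They never depend on the radius $r$, the word $u$, the level $j$, or the parameter $n$. The definition of $\alpha$ gives
$$2^{1-\alpha}\eta^\alpha=1,\qquad\text{and hence}\qquad 2^j\ge r^\alpha\iff\eta^jr\le r^\alpha.\tag{5}$$

Consider a tame action of level $m$. Let $u=s_1s_2\cdots$ be a finite word over $S$, with prefixes $u_i$ for $i\ge0$. The *inverted orbit* of $\omega\in\Omega$ is
$$\mathcal O(\omega,u)=\{\omega u_i^{-1}:0\le i\le|u|\}.$$

Let $j\ge\max(m,1)$. A point of $W_j$ is a *left end* if its binary part is $1^j$, and a *right end* if its binary part is $1^{j-1}0$. The *trajectory* of $w\in W_j$ is the sequence $(wu_i)_i$.

A *traverse* is a pair $(w,[i,i'])$ such that $wu_i$ and $wu_{i'}$ are ends of opposite kinds and no position strictly between them is an end. Let $t_w$ be the number of traverses of $w$, and put $\operatorname{tr}_j(u)=\sum_{w\in W_j}t_w$.

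Let $u|_w$ be the word over $A$ whose $i$-th letter is the section of $s_i$ at $wu_{i-1}$. It represents the section of $u$ at $w$. By (G4):

**(★)** The word $u|_w$ is a concatenation of at most $t_w+1$ blocks, each a word over $\{1,a\}$ or over $V$.

**Lemma 4.** *Let $\rho$ be tame of level $m<j$. Let $\rho^*$ be a tame action of level at most $j+1$ on the same set. Suppose that, for each $s\in S$, the permutations $\rho^*(s)$ and $\rho(s)$ agree on the points of $W_{j+1}$ that end in $1$. Then the traverse counts satisfy $\operatorname{tr}^*_{j+1}(u)\le\operatorname{tr}_j(u)$.*

*Proof.* Take a $\rho^*$-traverse in $W_{j+1}$. Its left end has last letter $1$, and its right end has last letter $0$. Consider the maximal subinterval of time that contains the visit to the left end and on which the last letter stays $1$. On this subinterval the trajectory follows $\rho$.

At the other extremity of the subinterval, some generator changes the last letter. By the hypothesis and (G4), the binary part there is $1^{j-1}01$.

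Deleting the last letter gives a piece of a $\rho$-trajectory in $W_j$ that joins ends of opposite kinds. Choose a traverse in this piece. Appending the letter $1$ recovers a piece of the original trajectory, and hence the original traverse. So we have defined an injection. ∎

**Lemma 5.** *For a fixed tame action $\rho$ of level $m$, and all words $u$ of length at most $r$, where $r\geq1$:*

*(a) $\operatorname{tr}_j(u)\le C\max(\eta^jr,r^\alpha)$ for all $j>m$;*

*(b) $|\mathcal O(\omega,u)|\le Cr^\alpha$, uniformly in $\omega\in\Omega$;*

*(c) $\log\operatorname{vol}_{\rho(\Lambda)}(r)\le Cr^\alpha$.*

*Proof.* Write $\operatorname{tr}^0$ for the traverse count of words over $A$ in the standard action of $\mathcal G$. Deleting the prefix in $W_m$ sends ends to ends of the same kind. Hence
$$\operatorname{tr}_j(u)\le\sum_{w\in W_m}\operatorname{tr}^0_{j-m}(u|_w).\tag{6}$$
In the same way, $\operatorname{tr}^0_j(v)\le\operatorname{tr}^0_{j-1}(v|_0)+\operatorname{tr}^0_{j-1}(v|_1)$ for $j\ge2$ and words $v$ over $A$.

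Following [1], give the letters the weights
$$\|1\|=0,\quad\|a\|=1-\eta^3,\quad\|b\|=\eta^3,\quad\|c\|=1-\eta^2,\quad\|d\|=1-\eta,$$
and extend them additively to words. From $\eta^3+\eta^2+\eta=2$ one checks that the weight is subadditive on $V$, and that
$$\big\|s|_0\big\|+\big\|s|_1\big\|\le\eta(\|s\|+\|a\|)\qquad(s\in V).$$

Let $\bar v$ be obtained from $v$ by multiplying out each maximal run of letters from $V$. Since $V$ fixes both ends, $\operatorname{tr}^0_j(\bar v)=\operatorname{tr}^0_j(v)$. The number of letters from $V$ in $\bar v$ exceeds the number of letters $a$ by at most one. So
$$\big\|\bar v|_0\big\|+\big\|\bar v|_1\big\|\le\eta\|v\|+1 .$$
The number $\operatorname{tr}^0_1(v)$ is twice the number of letters $a$ in $v$, so it is at most $5\|v\|$. Induction on $j$ now gives
$$\operatorname{tr}^0_j(v)\le5\big(\eta^{j-1}\|v\|+2^{j-1}-1\big).$$
By (6), $\operatorname{tr}_j(u)\le C(\eta^jr+2^j)$.

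Let $j_0$ be the least integer greater than $m$ with $2^{j_0}\ge r^\alpha$. Then $2^{j_0}\le2^{m+1}r^\alpha$. This proves (a) for $j\le j_0$, and (5) gives $\operatorname{tr}_{j_0}(u)\le Cr^\alpha$. For $j>j_0$, use the monotonicity given by Lemma 4 with $\rho^*=\rho$.

For (b), work at level $j_0$ and write $\omega=w_0x_0$ with $w_0\in W_{j_0}$. If $wx\in\mathcal O(\omega,u)$, then $x=x_0g^{-1}$, where $g$ is the value of a prefix of $u|_w$. By (★) there are at most $4(t_w+1)$ such values. So
$$|\mathcal O(\omega,u)|\le4\big(\operatorname{tr}_{j_0}(u)+|W_{j_0}|\big)\le Cr^\alpha .$$

Finally, $\operatorname{vol}_{\rho(\Lambda)}(r)\le|W_m|!\,\operatorname{vol}_{\mathcal G}(r)^{|W_m|}$, which gives (c) by (G1). ∎

We now return to Section 3 and prove estimates that are uniform in $n$. Put
$$D=\{\langle\omega,x_i\rangle_n:\omega\in\Omega'_{m_1},\ 1\le i\le\nu\}.$$
Let $\bar D\subseteq W'$ be the set of prefixes of its points, so that $D=\bar Do$. The size of $D$ does not depend on $n$, and all points of $\bar D$ end in $0$. For $s\in S$, the construction shows:

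- $\rho'(s)$ and $\tilde\rho(s)$ have the same image and the same section at every point of $W'\setminus\bar D$;
- $\delta'(s)=\sigma_s\rho'(s)$, where $\sigma_s\in E(H,D)$ has $H$-coordinates of word length at most $C$.

**Lemma 6.** *For all $n\ge m_1$, all $r\ge2$, and all words $u$ of length at most $r$:*

*(a) balls of radius $r$ in the Schreier graph of $\rho'$ on $\Omega'$ have at most $Cr$ points;*

*(b) $\log\operatorname{vol}_{\Gamma'}(r)\le Cr^\alpha\log r$;*

*(c) the $\rho'$-inverted orbit of each point of $D$ has at most $Cr^\alpha$ points.*

*Proof.* (a) Under $\rho'$, elements of $B$ change only the prefix in $W'_{m_1}$. The other generators act on the remaining tail by elements of $A$. So a ball has at most $|W'_{m_1}|(2r+1)$ points.

For (b) and (c), let $t_w$ count the $\rho'$-traverses of $w\in W'$. Lemma 4, applied to $\tilde\rho$ and $\rho'$, and Lemma 5(a), applied to the fixed action $\tilde\rho$, give
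$$\sum_{w\in W'}t_w\le C\max(\eta^{m'}r,r^\alpha).$$
If the maximum is $r^\alpha$, then $\sum t_w^\alpha\le\sum t_w\le Cr^\alpha$. Otherwise Hölder's inequality and (5) give
$$\sum t_w^\alpha\le|W'|^{1-\alpha}(C\eta^{m'}r)^\alpha\le Cr^\alpha .$$

Call $w$ *exceptional* if its $\rho'$-trajectory meets $\bar D$. Up to its first visit to $\bar D$, this trajectory is also the $\tilde\rho$-trajectory. So an exceptional $w$ is the prefix of a point in the $\tilde\rho$-inverted orbit of a point of $D$. By Lemma 5(b), there are at most $Cr^\alpha$ exceptional points. Hence
$$\sum_{w\text{ exceptional}}(t_w+1)^\alpha\le Cr^\alpha.\tag{7}$$

(b) At non-exceptional points, $\rho'(u)$ and $\tilde\rho(u)$ have the same image and section. There are at most $\exp(Cr^\alpha)$ possibilities for $\tilde\rho(u)$.

For exceptional $w$, both $w$ and $w\rho'(u)$ lie within distance $r$ of $\bar D$, and $t_w\le r$. By (a), there are at most $\exp(Cr^\alpha\log r)$ possible lists of exceptional triples $(w,w\rho'(u),t_w)$.

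Given such a list, (★) leaves at most $\prod_w\operatorname{vol}_{\mathcal G}(t_w+1)$ choices for the exceptional sections. This is at most $\exp(Cr^\alpha)$ by (G1) and (7).

(c) Let $wx$, with $w\in W'$, lie in the inverted orbit of a point of $D$. Then $w$ is exceptional, and $x=og^{-1}$ for the value $g$ of a prefix of $u|_w$.

Multiplying out the blocks of $u|_w$ gives a word $v$ of length at most $t_w+1$. The element $g$ is a prefix of $v$ times an element of $A$. So $x\in\bigcup_{s\in A}\mathcal O(os,v)$. By Lemma 5(b) for the standard action on $X$, with $B$ acting trivially, this set has at most $C(t_w+1)^\alpha$ points. Now sum over $w$ using (7). ∎

**Proposition 7.** *Let $\Delta$ be the group of a stage.*

*(a) If $H$ is torsion, amenable, or of subexponential growth, then so is $\Delta$.*

*(b) Under the hypothesis of Theorem B(2), $\log\operatorname{vol}_\Delta(r)\le Cr^\theta\log r$ for $r\ge2$. The same holds for the groups $\Delta'$ of Section 3, with $C$ independent of $n$.*

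*(c) For every $\varepsilon>0$, there are a finite generating set of $\Delta$ and a radius $r\ge1$ for which the ball has at most $e^{\varepsilon r}$ elements.*

*Proof.* The group $\Gamma\le T_m$ is torsion and amenable. The group $E(H,\Omega)$ is a directed union of subgroups of groups $H\wr\operatorname{Sym}(U)$ with $U$ finite. This proves the claims about torsion and amenability.

For a fixed stage, the estimates of Lemma 6 hold for $\rho$, $\Gamma$ and $D=\Omega_{m_1}$. This follows from Lemma 5 and the proof of Lemma 6(a). So the following count applies to $\Delta$, and it applies to $\Delta'$ uniformly in $n$.

Write $\delta(s)=\sigma_s\rho(s)$. For a word $u$ of length at most $r$,
$$\delta(u)=\sigma\rho(u),\qquad \sigma=\prod_i\rho(u_{i-1})\,\sigma_{s_i}\,\rho(u_{i-1})^{-1}.\tag{8}$$
The element $\sigma=f\pi$ is supported on the inverted orbits of the points of $D$. Together these contain at most $Cr^\alpha$ points, all in the $r$-neighbourhood of $D$, which has at most $Cr$ points. The word lengths of the values of $f$ sum to at most $Cr$.

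So there are at most $\exp(Cr^\alpha\log r)$ choices for $\rho(u)$, the support, the permutation $\pi$, and the lengths of the values of $f$. Therefore
$$\log\operatorname{vol}_\Delta(r)\le Cr^\alpha\log r+\max\sum_i\log\operatorname{vol}_H(l_i),$$
where the maximum is over families of at most $Cr^\alpha$ positive integers $l_i$ with $\sum l_i\le Cr$.

If $H$ has subexponential growth, then $\log\operatorname{vol}_H(l)\le\varepsilon l+C_\varepsilon$ for every $\varepsilon>0$. The right side is then $o(r)$, which completes (a). For (b), use
$$\sum l_i^\beta\le(Cr^\alpha)^{1-\beta}(Cr)^\beta\le Cr^\theta .$$

(c) Let $h_1,\dots,h_k$ generate $H$, and put $U=F\times X_0$. Given $r\ge2$, choose points $\xi_i,\zeta_i\in\Omega$ such that the $r$-neighbourhoods of $U,\xi_1,\zeta_1,\dots,\xi_k,\zeta_k$ in the Schreier graph of $\rho$ are pairwise disjoint. By Lemma 1, $\Delta$ is generated by
$$\rho(S)\cup\operatorname{Alt}(U)\cup\{e_{\xi_i,\zeta_i}(h_i)^{\pm1}:1\le i\le k\}.$$

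As in (8), a word of length at most $r$ in these generators equals $f\pi\rho(u)$, where $u$ is the subword of letters from $S$. Because the neighbourhoods are disjoint, $\pi$ is supported on the inverted orbits of the points of $U$, and $f$ is supported on those of the $\xi_i$ and $\zeta_i$. For the same reason, every value of $f$ has the form $h_i^{\,l}$ with $|l|\le r$.

By Lemma 5, the ball has at most $\exp(Cr^\alpha\log r)$ elements, with $C$ independent of $r$ and of the chosen points. Now take $r$ large. ∎

## 5. Proofs of the main results

**Proof of Theorem B.** Let $\Lambda(r)$ denote the ball of radius $r$ in $\Lambda$. We construct:

- stages $\delta_k$, with associated groups $\Delta_k,Q_k,L_k$ and kernels $N_k$;
- faithful transitive $Q_k$-sets $Z_k$;
- integers $2\le r_0<r_1<\cdots$.

They will satisfy
$$N_{k+1}\cap\Lambda(2r_k)=N_k\cap\Lambda(2r_k),\tag{9}$$
$$u\in\Lambda(k)\setminus N_k\ \Longrightarrow\ u\notin L_{k+1}\ \text{ and }\ L_k\le\langle u^{L_k}\rangle N_{k+1}.\tag{10}$$

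Start with the initial stage, and let $Z_0$ be a point. Suppose $\delta_k$ and $Z_k$ are given, with underlying set $\Omega$.

*Choice of $\bar H$.* A non-trivial element of $\Delta_k$ either moves a point of $\Omega$ or is a non-trivial function $\Omega\to H$. Since $H$ is residually finite, there is a finite quotient $\bar H$ such that $\delta_k(u)$ acts non-trivially on $\Omega\times\bar H$ for all $u\in\Lambda(k)\setminus N_k$. Fix the data of Section 3 with this $\bar H$ and $Z=Z_k$, leaving $n$ undetermined.

*Choice of $r_k$.* To *record* an element of $N_k$ means to take $r_k$ so large that the element lies in $\Lambda(2r_k)$. We impose finitely many requirements, each of which holds for all large $r_k$.

- **(i)** If $k\ge1$, consider each $u\in\Lambda(k-1)\setminus N_{k-1}$. The group $L_{k-1}$ has finite index in $\Lambda$, so it has a finite generating set. By (10) for $k-1$, each generator is a product $vv'$ with $v\in\langle u^{L_{k-1}}\rangle$ and $v'\in N_k$. Record all these $v'$.
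- **(ii)** If $H$ is torsion, record for each $u\in\Lambda(k)$ a positive power of $u$ that lies in $N_k$.
- **(iii)** If $H$ is amenable, require that the ball of radius $r_k-1$ in $\Delta_k$ contains a non-empty set $U$ with $|US\setminus U|\le|U|/(k+1)$.
- **(iv)** If $H$ has subexponential growth, require $\log\operatorname{vol}_{\Delta_k}(r_k)\le r_k/(k+1)$.
- **(v)** Under the hypothesis of Theorem B(2), require $\log r_k\ge C$, where $C$ is the constant for the groups $\Delta'$ in Proposition 7(b).
- **(vi)** Apply Proposition 7(c) with $\varepsilon=1/(k+1)$, obtaining a generating set and a radius $r$. Lift this generating set to $\Lambda$. Record relations that express each $s\in S$ in the lifts. Also record all elements of $N_k$ that have length at most $2r$ in the lifts.

Requirements (ii)–(iv) can be met by Proposition 7(a).

*Choice of $n$.* By Proposition 3, for large $n$ the stage $\delta_{k+1}=\delta'$ satisfies (9) and (10). Moreover $L_{k+1}\le L_k$ and
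$$Q_{k+1}=\operatorname{Alt}(Y_k)\wr_{Z_k}Q_k$$
for some finite set $Y_k$. Let $Z_{k+1}=Y_k^{Z_k}$ with the product action, which is faithful and transitive. This completes the induction.

*The limit.* By (9), each $u\in\Lambda$ lies either in almost all $N_k$ or in only finitely many. Let $N$ be the normal subgroup of elements of the first kind, and put
$$G=\Lambda/N .$$
Then $N$ and $N_k$ agree on $\Lambda(2r_k)$. So all recorded elements lie in $N$, and $G$ and $\Delta_k$ have the same ball of radius $r_k$. Every $\delta_k$ is injective on $\mathcal G$ and on $B$. Hence $G$ contains $\mathcal G$ and $H$, and in particular $G$ is infinite.

*$G$ is h.j.i.* For $l\ge k$ we have $N_l\le L_l\le L_k$, so $N\le L_k$. Put $G_k=L_k/N$, so that $G/G_k=Q_k$.

Let $1\ne g\in G$ be represented by $u\in\Lambda$. For all large $k$ we have $u\in\Lambda(k)\setminus N_k$. By (10) and (i),
$$g\notin G_{k+1}\quad\text{and}\quad G_k\le\langle g^{G_k}\rangle\qquad\text{for all large }k.\tag{11}$$
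The first assertion shows that $G$ is residually finite.

Let $G^*$ be a subgroup of finite index in $G$. Its normal core is non-trivial, so by (11) it contains $G_k$ for all large $k$. If $M$ is a normal subgroup of $G^*$ and $1\ne g\in M$, then $G_k\le\langle g^{G_k}\rangle\le M$ for large $k$. So $M$ has finite index, and $G$ is h.j.i.

*Property (4).* We have just seen that every subgroup of finite index contains some $G_k$. Hence $\widehat G=\varprojlim Q_k$. By the choice of the sets $Z_k$, this is the iterated wreath product of the groups $\operatorname{Alt}(Y_k)$ with respect to product actions.

*Properties (1) and (3).* Torsion follows from (ii), and amenability follows from (iii) and Følner's criterion. By submultiplicativity, the exponential growth rate of a finite generating set is $\inf_r\operatorname{vol}(r)^{1/r}$. So (iv) gives subexponential growth. By (vi), for every $k$ the group $G$ has a finite generating set with growth rate at most $e^{1/(k+1)}$.

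*Property (2).* By Proposition 7(b), there is $r_*$ such that
$$\log\operatorname{vol}_{\Delta_0}(r)\le r^\theta(\log r)^2\qquad\text{for all }r\ge r_* .$$
If this bound holds for $\Delta_k$, then it holds for $\Delta_{k+1}$. Indeed, for $r\le r_k$ the balls agree by (9), and for $r\ge r_k$ it follows from (v) and Proposition 7(b). So it holds for every $\Delta_k$, and hence for $G$. ∎

**Proof of Theorem A.** Apply Theorem B with $H=1$ and $\beta=0$. This gives an h.j.i. torsion group $G$ with $\log\operatorname{vol}_G(r)\le r^\alpha(\log r)^2$ for large $r$. Since $G$ contains $\mathcal G$, (G1) gives $\log\operatorname{vol}_G(r)\ge r^{\alpha-o(1)}$. ∎

**Proof of Corollary C.** (1) There are continuum many pairwise non-isomorphic finitely generated residually finite groups of intermediate growth [10]. By Theorem B, each embeds in a finitely generated h.j.i. group of intermediate growth. A countable group has only countably many finitely generated subgroups, so continuum many such h.j.i. groups must occur.

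(2) Apply Theorem B to the lamplighter group $(\mathbb Z/2)\wr\mathbb Z$ and to the free group of rank two. Both are residually finite and have exponential growth.

(3) Subgroups of h.j.i. groups are residually finite. Conversely, every countable residually finite group embeds in a 2-generator residually finite group [22], to which Theorem B applies. ∎
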